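\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\bL}{\boldsymbol\Lambda}
\DeclareMathOperator{\vol}{vol}

\title[The periodic Lorentz gas in a curved container]{Boltzmann--Grad limit and exponential relaxation of the periodic Lorentz gas in a curved container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

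\begin{abstract}
We prove that the periodic Lorentz gas confined by a curved reflecting wall has a Boltzmann--Grad limit, in every dimension $d\ge2$. The result covers every convex container with real analytic boundary, and the generic smooth container of positive curvature. In the interior the limit is the random flight of Marklof and Str\"ombergsson. Each reflection at the wall replaces the random lattice that drives the flight by an independent one. Consequently the free path has an exponential tail and, in a convex container, the particle approaches equilibrium exponentially fast. Both statements are false without the wall.

The main tools are unipotent invariance of limit measures, Ratner's measure classification theorem and the invariance of the Liouville measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, let $\cL\subset\R^d$ be a lattice of covolume one and let $\Omega\subset\R^d$ be a domain. For small $\rho>0$ put $\varepsilon=\rho^{(d-1)/d}$, and let $\cP_\rho$ be the set of $y\in\varepsilon\cL$ for which the closed ball of center $y$ and radius $\rho$ lies in $\Omega$. We call these balls \emph{scatterers} and $\partial\Omega$ the \emph{wall}. The periodic Lorentz gas in $\Omega$ is a point particle that moves at unit speed and is reflected specularly by the scatterers and the wall. Its position and velocity at time $t$ form a point $\Xi_\rho(t)$ of $M=\Omega\times S$, where $S$ is the unit sphere. The choice of $\varepsilon$ keeps the mean free path of order one, and $\rho\to0$ is the Boltzmann--Grad limit.

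For Poisson distributed scatterers this limit is governed by the linear Boltzmann equation \cite{Ga,Sp,BBS}. For periodic scatterers it is not \cite{Go}, because the probability of a free path longer than $t$ is of order $1/t$ \cite{BGW,MS3}. The correct limit in the whole space was found by Caglioti and Golse \cite{CG} for $d=2$, under an independence hypothesis, and by Marklof and Str\"ombergsson in general. We recall its description.

Let $X$ be the space of lattices of covolume one in $\R^d$ and $Y$ the space of their translates, with invariant probability measures $m_X$ and $m_Y$. Given $v\in S$, write $p_\perp=p-(p\cdot v)v$ and
\[
Z(v,\ell)=\{p\in\R^d: 0<p\cdot v<\ell,\ |p_\perp|<1\}.
\]
A particle with velocity $v$ and \emph{impact vector} $b\in v^\perp$, $|b|<1$, hits the unit ball at $n=b-\sqrt{1-|b|^2}\,v$. It leaves with the velocity and \emph{exit vector}
\begin{equation}\label{scatter}
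v_+=(2|b|^2-1)v+2\sqrt{1-|b|^2}\,b,\qquad w_+=n-(n\cdot v_+)v_+ .
\end{equation}

The \emph{flight process} $\Xi$ is a sequence of straight flights at unit speed. Suppose a flight starts at $q$ in the direction $v$, and let $\ell\le\infty$ be the distance to the wall in that direction. We draw a random set $\Pi$ as follows.
\begin{enumerate}
\item[(F1)] At time zero, $\Pi$ has law $m_Y$, independently of $(q,v)$.
\item[(F2)] After a collision with exit vector $w$, $\Pi=\Lambda-w$, where $\Lambda$ has law $m_X$ and is independent of the past.
\end{enumerate}
If $\Pi$ meets $Z(v,\ell)$, let $p$ be the point of the intersection with the least $\xi=p\cdot v$. The particle travels the distance $\xi$ and then collides with impact vector $b=-p_\perp$. When $\Omega=\R^d$ such a point exists almost surely.

\begin{theorem}[Marklof--Str\"ombergsson \cite{MS1,MS2}]\label{thm:MS}
Let $\Omega=\R^d$ and let $\Xi_\rho(0)$ have a fixed absolutely continuous law. Then the finite-dimensional distributions of $\Xi_\rho$ converge to those of $\Xi$.
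\end{theorem}

This theorem has been extended to polycrystals \cite{MS5}, to quasicrystals and other point sets \cite{MS6}, and polyhedral scatterers were recently studied in \cite{LM}. These works concern a medium without boundary. As far as we know, the limit has not been determined for any curved container. The question is not only technical. The limiting particle remembers the lattice along its line of flight, and a boundary condition has to say what the wall does to this memory. The answer depends on the wall. In a cube parallel to the axes of $\cL=\mathbb Z^d$, for instance, the reflected particle sees a translate of the mirror image of the lattice that it saw before.

From now on $\Omega$ is bounded with $C^\infty$ boundary, and $\lambda$ is the normalized Liouville measure on $M$. The \emph{empty billiard} is the billiard in $\Omega$ without scatterers. Its trajectory from $z=(q,v)\in M$ consists of chords with initial points $q^j$, directions $v^j$ and lengths $\ell^j$, where $j\ge0$ and $(q^0,v^0)=z$.

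\begin{definition}\label{def:nondeg}
The container $\Omega$ is \emph{nondegenerate} if for every $k\ge1$ the law of $(v^0,v^k)$ under $\lambda$ is absolutely continuous on $S\times S$.
\end{definition}

We complete the definition of $\Xi$ by a rule at the wall.
\begin{enumerate}
\item[(F3)] If $\Pi$ misses $Z(v,\ell)$, the particle reaches the wall and is reflected specularly. The next flight uses a new set $\Pi$ with law $m_Y$, independent of the past.
\end{enumerate}
Let $z_0$ be the initial state, $T_m$ the time of the $m$-th collision with a scatterer and $z_m\in M$ the state just after it. Our main theorem says that (F3) is the correct rule.

\begin{theorem}\label{thm:main}
Let $\Omega$ be nondegenerate, and let $\Xi_\rho(0)$ have a fixed law $\mu\ll\lambda$. As $\rho\to0$, the sequence $(z_0,T_1,z_1,T_2,z_2,\dots)$ of the Lorentz gas converges in law to that of the flight process $\Xi$ with initial law $\mu$. Moreover the finite-dimensional distributions of $\Xi_\rho$ converge to those of $\Xi$.
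\end{theorem}

\begin{theorem}\label{thm:containers}
Every bounded convex domain with real analytic boundary is nondegenerate. Among the smooth convex domains with positive curvature, the nondegenerate ones form a residual set in the $C^\infty$ topology.
\end{theorem}

The wall changes the long-time behavior of the gas. Let $\sigma$ be the volume of the unit ball in $\R^{d-1}$, let $D$ be the diameter of $\Omega$, and put $G(\ell)=m_Y\{\Lambda:\Lambda\cap Z(v,\ell)=\emptyset\}$. Let $\ell^j(t)$ be the length of the part of the $j$-th chord that the empty billiard covers before time $t$.

\begin{corollary}\label{cor:path}
Under the assumptions of Theorem \ref{thm:main}, for every $t>0$,
\[
\lim_{\rho\to0}\Prob(T_1>t)=\int_M\prod_{j\ge0}G(\ell^j(t))\,d\mu\le(1+\sigma D)^{-t/D}.
\]
\end{corollary}

\begin{theorem}\label{thm:relax}
Let $\Omega$ be convex and nondegenerate. There are $C,c>0$, depending only on $\Omega$, such that for every initial law $\mu\ll\lambda$, every $t\ge0$ and every Borel set $A\subset M$,
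\[
|\Prob(\Xi(t)\in A)-\lambda(A)|\le Ce^{-ct}.
\]
\end{theorem}

On the flat torus, exponential convergence to equilibrium is known to fail \cite{Go,CG}. See \cite{Pi} for recent results in that setting.

\begin{remark}
Let $(\xi,b)$ describe the next collision on the current line of flight, ignoring the wall, and let $\Phi(\xi,b)$ be its density when $\Pi$ has law $m_Y$. The kinetic equation of \cite{CG,MS2} is an equation for a density $f(t,q,v,\xi,b)$. In these variables (F3) is the boundary condition
\[
f(t,q,v,\xi,b)=\Phi(\xi,b)\iint f(t,q,R_qv,\xi',b')\,d\xi'\,db'
\]
for $q\in\partial\Omega$ and inward $v$, where $R_q$ is the reflection in the tangent plane.
\end{remark}

\begin{remark}
We do not know whether every smooth strictly convex domain is nondegenerate. The conclusion of Theorem \ref{thm:main} for a given $\Omega$ implies Ivrii's conjecture \cite{Iv} for $\Omega$, namely that the periodic trajectories of the empty billiard have measure zero. Indeed, a particle that completes one period without a collision never has one. Since $G>0$, a set of periodic trajectories of positive measure would contradict Corollary \ref{cor:path}. We also note that our proof gives no rate of convergence in $\rho$.
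\end{remark}

\begin{example}
All the results above apply to balls and ellipsoids, with any lattice $\cL$. These billiards are integrable, so the loss of memory is not caused by chaotic motion in the container. In a disc the angles of $v^0,v^1,v^2,\dots$ form an arithmetic progression, and any two consecutive ones determine the rest. The lattices seen along the chords are nevertheless asymptotically independent.
\end{example}

The example shows the main difficulty. A trajectory depends on $2d-2$ parameters, whereas we need the joint equidistribution of arbitrarily many lattices, so mixing is not enough. The closest earlier results \cite{MS4,MS5} use Ratner's theory to prove independence for incommensurable lattices, which are related by fixed linear maps. Here the directions $v^j$ are nonlinear functions of one another.

Turning the initial velocity by an angle of order $\rho$ moves all the lattices by a unipotent element, which depends on the trajectory. Limit measures with such a parameter-dependent invariance were exploited by Shah \cite{Sh} for translates of curves, and Zhang \cite{Zh} calls them locally unipotent invariant. In those papers the group is twisted into a fixed one and the singular sets are then excluded by linearization. We condition on the parameter, and we replace linearization by the principle, going back to Ratner \cite{Ra1}, that pairwise independent unipotent joinings are independent. To pass from one collision to the next we turn the initial velocity by $\rho^{m+1}$. This leaves everything before the $m$-th collision asymptotically unchanged and shears all the lattices seen after it. The argument does not use the uniform limit theorems on which the iteration in \cite{MS2} is based.

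We use the following conventions.

(1) A \emph{collision} is always with a scatterer, and a \emph{reflection} is always at the wall. Subscripts count collisions and superscripts count reflections.

(2) A state $z\in M$ is \emph{regular} if all reflections of its empty trajectory are transversal and $\sum_j\ell^j=\infty$. Almost every state is regular, and billiard flows preserve the Liouville measure \cite[Ch.~6]{CFS}. Each $q^j,v^j,\ell^j$ is a smooth function near a regular state.

(3) If the particle starts inside a scatterer, or has no $m$-th collision, the undefined variables take an isolated cemetery value. The probability of this will be seen to tend to zero.

(4) We let $\rho\to0$ along an arbitrary sequence, and we pass to subsequences without changing notation.

Section \ref{sec:shears} contains the independence criterion. In Section \ref{sec:empty} we apply it to the lattices along the empty billiard, and in Section \ref{sec:exit} we transfer the result to particles leaving a scatterer. Theorem \ref{thm:main} and Corollary \ref{cor:path} are proved in Section \ref{sec:main}, assuming a geometric lemma whose proof is given in Section \ref{sec:stab}. Theorems \ref{thm:containers} and \ref{thm:relax} are proved in Sections \ref{sec:containers} and \ref{sec:relax}.

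\section{Shears on spaces of lattices}\label{sec:shears}

We identify $X$ with $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\mathbb Z)$ and $Y$ with $\mathrm{ASL}_d(\R)/\mathrm{ASL}_d(\mathbb Z)$. The measure $m_Y$ is the law of $\Lambda+x$, where $\Lambda$ has law $m_X$ and $x$ is uniform in $\R^d/\Lambda$. We call $\Lambda$ the \emph{linear part} of $\Lambda+x$. Unfolding gives, for integrable or nonnegative $h$,
\begin{equation}\label{unfold}
\int_Y\sum_{p\in\Lambda}h(p,\Lambda-p)\,dm_Y(\Lambda)=\int_{\R^d}\int_Xh(p,\Lambda)\,dm_X(\Lambda)\,dp .
\end{equation}
By Siegel's formula \cite{Si}, the mean number of nonzero points of $\Lambda\in X$ in a Borel set is the volume of the set. For primitive points it is the volume divided by $\zeta(d)$.

\begin{lemma}[cf.\ \cite{At}]\label{lem:G}
We have $G(\ell)\le(1+\sigma\ell)^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{unfold} and Siegel's formula, the number of points of $\Lambda\in Y$ in $Z(v,\ell)$ has mean $\sigma\ell$ and second moment $\sigma\ell+(\sigma\ell)^2$. Apply the Cauchy--Schwarz inequality.
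\end{proof}

For $v\in S$ and $\eta,\zeta\in v^\perp$ define the \emph{shear}
\[
u(v;\eta,\zeta):p\longmapsto p-(p\cdot v)\eta-\zeta .
\]
For fixed $v$ the shears form an abelian unipotent subgroup of $\mathrm{ASL}_d(\R)$. Consider a finite or countable product of copies of $X$ and $Y$. A \emph{shear flow} on it is a flow that acts on the $j$-th factor by $u(v^j;s\eta^j,s\zeta^j)$, $s\in\R$, where $\eta^j\ne0$ for all $j$ and $\zeta^j=0$ if the factor is $X$.

We quote two theorems. In both, $H$ is a connected Lie group with Lie algebra $\mathfrak h$, and $x\in\mathfrak h$ is ad-nilpotent.

\begin{theorem}[Moore \cite{Mo}]\label{thm:moore}
Let $\mathfrak n$ be the smallest ideal containing $[x,\mathfrak h]$. In any unitary representation of $H$, a vector fixed by $\exp(\R x)$ is fixed by $\exp\mathfrak n$.
\end{theorem}

\begin{theorem}[Ratner \cite{Ra2}]\label{thm:ratner}
Let $\Gamma\subset H$ be a discrete subgroup. Every ergodic $\exp(\R x)$-invariant probability measure on $H/\Gamma$ is the invariant measure on a closed orbit of a closed subgroup of $H$.
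\end{theorem}

\begin{lemma}\label{lem:erg}
Every shear flow is ergodic for the product of the measures $m_X$ and $m_Y$.
\end{lemma}

\begin{proof}
It suffices to treat finite products. The linear part of the generator is nonzero in each simple factor $\mathfrak{sl}_d$. Hence the ideal $\mathfrak n$ of Theorem \ref{thm:moore} projects onto the sum of these factors. Its brackets with translations then span all translations, so $\mathfrak n$ is the whole Lie algebra.
\end{proof}

We shall often use that ergodic measures are \emph{extremal}: if an ergodic measure is an average of invariant probability measures, then almost all of them are equal to it.

\begin{proposition}\label{prop:indep}
Let $\nu$ be a probability measure on $Y^{k}$ that is invariant under a shear flow. Suppose that each coordinate has law $m_Y$, and that the linear parts of any two coordinates have joint law $m_X\times m_X$. Then $\nu=m_Y^{k}$.
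\end{proposition}

\begin{proof}
By Lemma \ref{lem:erg} and extremality, almost every ergodic component of $\nu$ satisfies the same hypotheses. So we may assume that $\nu$ is ergodic. By Theorem \ref{thm:ratner} it is the invariant measure on an orbit of a group with Lie algebra $\mathfrak l\subset(\mathfrak{sl}_d\ltimes\R^d)^{k}$. An orbit of lower dimension is a null set. Therefore $\mathfrak l$ projects onto each factor $\mathfrak{sl}_d\ltimes\R^d$, and its image $\mathfrak s$ in $\mathfrak{sl}_d^{\,k}$ projects onto each pair of factors.

We first apply the usual Goursat--Ribet argument to $\mathfrak s$. Fix $i$. For each $j\neq i$ there is an element of $\mathfrak s$ with zero $j$-th component and prescribed $i$-th component. An iterated bracket of such elements, one for each $j\ne i$, lies in the $i$-th factor. Since $\mathfrak{sl}_d$ is perfect, these brackets span that factor. Thus $\mathfrak s=\mathfrak{sl}_d^{\,k}$.

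The kernel $\mathfrak r=\mathfrak l\cap(\R^d)^{k}$ is an $\mathfrak s$-submodule. The $k$ copies of $\R^d$ are irreducible and pairwise nonisomorphic, so $\mathfrak r$ is the sum of some of them. By Levi's theorem $\mathfrak l$ is the sum of $\mathfrak r$ and a semisimple subalgebra. If the $i$-th copy were missing from $\mathfrak r$, the $i$-th projection of $\mathfrak l$ would be semisimple, which it is not. Hence $\mathfrak l$ is the whole Lie algebra.
\end{proof}

We also record two standard facts about convergence in law in Polish spaces.

(P1) Let $z$ have law $\lambda$. The pair $(z,W_\rho(z))$ converges to a law with conditional measures $\nu_z$ if and only if
\[
\int h(z)F(W_\rho(z))\,d\lambda\longrightarrow\int h(z)\nu_z(F)\,d\lambda
\]
for all $h\in L^1(\lambda)$ and all bounded continuous $F$. This holds because continuous functions are dense in $L^1(\lambda)$.

(P2) Let $W_\rho,W'_\rho$ be functions of $z$, let $W_\rho$ converge in law to $\nu$, and let $\Psi$ be a Borel map. Suppose that for $\nu$-almost every $x$ the following holds: along any subsequence and for any points $z_\rho$, if $W_\rho(z_\rho)\to x$ then $W'_\rho(z_\rho)\to\Psi(x)$. Then $(W_\rho,W'_\rho)$ converges in law to $(\mathrm{id},\Psi)_*\nu$. To see this, use Skorokhod's theorem to realize the pairs on one probability space so that $W_\rho$ converges almost surely. Each pair lies almost surely in the closure of the set of values of $(W_\rho,W'_\rho)$, so the hypothesis applies.

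\section{The lattices along the empty billiard}\label{sec:empty}

Put $A_\rho(v)p=(p\cdot v)v+\rho^{-1}p_\perp$. This map has determinant $\varepsilon^{-d}$, so we may define
\[
L_\rho(v)=A_\rho(v)\,\varepsilon\cL\in X,\qquad \Lambda_\rho(q,v)=A_\rho(v)(\varepsilon\cL-q)\in Y .
\]
A point $p\in\Lambda_\rho(q,v)$ stands for the center $q+(p\cdot v)v+\rho p_\perp$. For regular $z$ let
\[
\Lambda^j_\rho(z)=\Lambda_\rho(q^j,v^j),\qquad \bL_\rho(z)=(\Lambda^0_\rho(z),\Lambda^1_\rho(z),\dots)\in Y^\N .
\]
We shall use the equidistribution of large spheres in $X$, which is a consequence of mixing. It states that for $h\in L^1(S)$ and bounded continuous $F$,
\begin{equation}\label{spheres}
\int_Sh(v)F(L_\rho(v))\,dv\longrightarrow\int_Sh\,dv\int_XF\,dm_X .
\end{equation}
See \cite[\S5]{MS1}. There the lattice is written in a frame attached to $v$, which makes no difference because $m_X$ is rotation invariant.

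Let $z=(q,v)$ be regular. Vary $q$ with velocity $\zeta\in v^\perp$ and $v$ with velocity $\eta\in v^\perp$. Let $\eta^j$ be the derivative of $v^j$, and let $\zeta^j$ be the component of the derivative of $q^j$ orthogonal to $v^j$. The billiard map is symplectic on the space of oriented lines \cite{Ta}. So $(\zeta,\eta)\mapsto(\zeta^j,\eta^j)$ is an isomorphism that preserves the form $\zeta\cdot\eta'-\zeta'\cdot\eta$.

From now on we take $\zeta=0$, which corresponds to a point source at $q$. We set
\[
u_z(\eta)=\big(u(v^j;\eta^j,\zeta^j)\big)_{j\ge0},\qquad U_z=\{u_z(\eta):\eta\in v^\perp\},\qquad B^j(\xi)\eta=\zeta^j+\xi\eta^j .
\]
Since $\zeta^0=0$, the group $U_z$ acts both on $Y^\N$ and on
\[
E=X\times Y\times Y\times\cdots .
\]
We write $m_E$ for the product measure on $E$.

\begin{lemma}\label{lem:linear}
\textup{(a)} For regular $z$ and each $j$, the map $B^j(\xi):v^\perp\to(v^j)^\perp$ is invertible for all but finitely many $\xi$.

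\textup{(b)} For almost every $z$, the group $U_z$ contains a shear flow.
\end{lemma}

\begin{proof}
(a) Write $\zeta^j=P\eta$ and $\eta^j=Q\eta$ in orthonormal bases. Then $P^TQ$ is symmetric, and $P$ and $Q$ have no common kernel. Hence $(P+iQ)^*(P+iQ)=P^TP+Q^TQ$ is positive definite. So the polynomial $\det(P+\xi Q)$ does not vanish at $\xi=i$.

(b) For general $\zeta$ write $\eta^j=C\zeta+Q\eta$. The maps $C$ and $Q$ are not both zero. Moving the source to $q+sv$ replaces $Q$ by $Q-sC$, which vanishes for at most one $s$. By Fubini's theorem, for almost every $z$ all the maps $\eta\mapsto\eta^j$ are nonzero. Choose $\eta$ outside their countably many kernels.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $z_\rho=(q_\rho,v_\rho)$ tend to a regular state $z$, and let $z'_\rho=(q'_\rho,v'_\rho)$ satisfy
\[
q'_\rho-q_\rho=o(\rho),\qquad (v'_\rho-v_\rho)/\rho\to\eta .
\]
Then for each $j$ there are $g^j_\rho\in\mathrm{ASL}_d(\R)$, tending to the $j$-th component of $u_z(\eta)$, such that $\Lambda^j_\rho(z'_\rho)=g^j_\rho\Lambda^j_\rho(z_\rho)$. The map $g^j_\rho$ matches points that stand for the same center. The linear part of $g^0_\rho$ carries $L_\rho(v_\rho)$ to $L_\rho(v'_\rho)$.
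\end{lemma}

\begin{proof}
Let $(x,e)$ and $(x',e')$ be the initial points and directions of the $j$-th chords of $z_\rho$ and $z'_\rho$. By smoothness, $(e'-e)/\rho\to\eta^j$, and $(x'-x)/\rho$ tends to a vector whose component orthogonal to $v^j$ is $\zeta^j$. Put
\[
g^j_\rho(p)=A_\rho(e')A_\rho(e)^{-1}p-A_\rho(e')(x'-x).
\]
This map sends $A_\rho(e)(y-x)$ to $A_\rho(e')(y-x')$ for every $y$, and $A_\rho(e')(x'-x)\to\zeta^j$. Moreover $A_\rho(e)^{-1}p=(p\cdot e)e+\rho p_\perp$. Since $1-e\cdot e'=O(\rho^2)$, we have
\[
A_\rho(e')e=e-(e'-e)/\rho+O(\rho),\qquad \rho A_\rho(e')p_\perp=p_\perp+O(\rho|p|).
\]
Thus $g_\rho^j(p)\to p-(p\cdot v^j)\eta^j-\zeta^j$.
\end{proof}

\begin{proposition}\label{prop:empty}
Let $\Omega$ be nondegenerate and let $z$ have law $\lambda$. Then $(z,\bL_\rho(z))$ converges in law to $\lambda\times m_Y^\N$.
\end{proposition}

\begin{proof}
\emph{Step 1: one lattice.} When $q$ runs over a fundamental cell of $\varepsilon\cL$, the set $\Lambda_\rho(q,v)$ runs uniformly over the translates of $L_\rho(v)$. The cells shrink to points, so \eqref{spheres} shows that $(z,\Lambda_\rho(z))$ converges to $\lambda\times m_Y$.

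Let $\varphi_t$ be the flow of the empty billiard. Let $M_{j,t}$ be the set of regular $z$ for which $\varphi_tz$ lies in the interior of the $j$-th chord. For fixed $j$, these sets with $t$ rational cover almost all of $M$. On $M_{j,t}$ we have
\[
\Lambda^j_\rho(z)=\Lambda_\rho(\varphi_tz)+a(z),\qquad a(z)=(t-\ell^0-\dots-\ell^{j-1})v^j .
\]
The map $\varphi_t$ preserves $\lambda$, and translations preserve $m_Y$. Approximating $a$ by simple functions and using (P1), we find that $(z,\Lambda^j_\rho(z))$ converges to $\lambda\times m_Y$.

\emph{Step 2: two linear parts.} Let $i<j$. On $M_{i,t}$ the pair $(v^i,v^j)$ equals $(v^0,v^{j-i})\circ\varphi_t$. By nondegeneracy, for every $h\in L^1(\lambda)$ the image of $h\,d\lambda$ under $(v^i,v^j)$ has a density in $L^1(S\times S)$. Approximate this density by sums of products and apply \eqref{spheres} in each variable. It follows that $(z,L_\rho(v^i),L_\rho(v^j))$ converges to $\lambda\times m_X\times m_X$.

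\emph{Step 3: invariance.} By Step 1 the laws of $(z,\bL_\rho(z))$ are tight. Let $\nu$ be a limit point, with conditional measures $\nu_z$ on $Y^\N$. For a skew-symmetric matrix $R$, the map $z=(q,v)\mapsto z'=(q,e^{\rho R}v)$ preserves $\lambda$. So $(z',\bL_\rho(z'))$ also converges to $\nu$. By Lemma \ref{lem:perturb} and (P2), it converges to the image of $\nu$ under
\[
(z,\bL)\longmapsto(z,u_z(Rv)\bL).
\]
Thus $\nu$ is invariant under this map. Let $R$ run over a countable dense set. The vectors $Rv$ are then dense in $v^\perp$, so $\nu_z$ is $U_z$-invariant for almost every $z$.

By Steps 1 and 2 and Lemma \ref{lem:linear}(b), for almost every $z$ the finite-dimensional marginals of $\nu_z$ satisfy the hypotheses of Proposition \ref{prop:indep}. Hence $\nu_z=m_Y^\N$.
\end{proof}

\section{Nondivergence of the lattices seen from a scatterer}\label{sec:exit}

In this section and the next, $\Omega$ is nondegenerate. An \emph{exit state} is a point $z=(y+\rho n,v)$, where $y\in\cP_\rho$ and $n=w+\sqrt{1-|w|^2}\,v$ with $w\in v^\perp$, $|w|<1$. Since $\rho^{d-1}=\varepsilon^d$, the flux of the measure $dq\,dv$ out of the scatterers is
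\[
\kappa_\rho=\varepsilon^d\sum_{y\in\cP_\rho}\delta_y\,dv\,dw .
\]
Its total mass tends to $\sigma\vol(M)$. Regularity depends only on the chord through a state, so $\kappa_\rho$-almost every exit state is regular. For an exit state we have
\begin{equation}\label{exitlattice}
\Lambda_\rho(z)=L_\rho(v)-w-\rho(n\cdot v)v .
\end{equation}
We therefore record the linear lattice in the first coordinate, and put
\[
\bL^*_\rho(z)=(L_\rho(v),\Lambda^1_\rho(z),\Lambda^2_\rho(z),\dots)\in E .
\]

\begin{proposition}\label{prop:exit}
The image of $\kappa_\rho$ under $z\mapsto(z,w,\bL^*_\rho(z))$ converges weakly to $dq\,dv\,dw\times m_E$.
\end{proposition}

\begin{proof}
The total masses converge to the right value. So it suffices to test against a continuous function $F(q,v,w,\Lambda^0,\dots,\Lambda^k)$ with compact support in $\{q\in\Omega,\ |w|<1\}\times X\times Y^k$, which we extend by zero. Choose $\delta>0$ such that $F=0$ when $q$ is within $2\delta$ of the wall. Let $\chi$ be a continuous function supported in $(0,\delta)$ with integral one. On $M\times Y^{k+1}$ define
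\[
\widehat F=\sum_{p\in\Lambda^0}\chi(p\cdot v)\,F\big(q+(p\cdot v)v,\ v,\ -p_\perp,\ \Lambda^0-p,\ \Lambda^1,\dots,\Lambda^k\big).
\]
A term is nonzero only if $p$ lies in a fixed bounded set and the linear part of $\Lambda^0$ lies in a fixed compact set. Hence $\widehat F$ is bounded and continuous. By Proposition \ref{prop:empty} and \eqref{unfold},
\[
\int_M\widehat F(z,\bL_\rho(z))\,dq\,dv\longrightarrow\int F\,dq\,dv\,dw\,dm_E .
\]

We now compute the left side. In the term that belongs to the center $y$, substitute $q=y-\xi v+\rho w$ with $w\in v^\perp$. Then
\[
dq=\varepsilon^d\,d\xi\,dw,\qquad p=\xi v-w,\qquad \Lambda^0_\rho(z)-p=L_\rho(v).
\]
For small $\rho$, the term vanishes unless $y\in\cP_\rho$ and $z$ lies on the same chord as the exit state given by $(y,v,w)$. In that case the two states have the same lattices $\Lambda^j_\rho$ for $j\ge1$. The first argument of $F$ is $y+\rho w$, which is within $\rho$ of the exit point. After integration over $\xi$, the left side becomes $\int F(z,w,\bL_\rho^*(z))\,d\kappa_\rho+o(1)$.
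\end{proof}

Let $z_0$ have law $\lambda$. The Lorentz gas preserves the Liouville measure. Hence, for any set $A$ of exit states, the mean number of collisions with exit state in $A$ during a time interval of length $T$ is
\begin{equation}\label{flux}
T\kappa_\rho(A)/\vol(M).
\end{equation}
Let $w_m$ denote the exit vector of the $m$-th collision.

\begin{corollary}\label{cor:tight}
Let $z_0$ have law $\lambda$, and suppose that $T_m$ is tight as $\rho\to0$. Then $(z_m,w_m,\bL^*_\rho(z_m))$ is tight, and every limit law is absolutely continuous with respect to $dq\,dv\,dw\times m_E$.
\end{corollary}

\begin{proof}
By \eqref{flux}, the law of $z_m$ restricted to the event $T_m\le T$ is at most $T\kappa_\rho/\vol(M)$. Apply Proposition \ref{prop:exit} and let $T\to\infty$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

A \emph{block} is a triple $(z,w,\bL)$ of one of two types. In a block of initial type, $w=0$ and $\bL\in Y^\N$. In a block of exit type, $w\in v^\perp$, $|w|<1$ and $\bL\in E$. In both cases put $\Pi^0=\Lambda^0-w$, and $\Pi^j=\Lambda^j$ for $j\ge1$.

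\begin{definition}
A block is \emph{good} if $z$ is regular and the following hold.
\begin{enumerate}
\item No $\Pi^j$ has a point on the boundary of $Z(v^j,\ell^j)$, apart from the point $-w\in\Pi^0$ in a block of exit type. Distinct points of $\Pi^j$ have distinct values of $p\cdot v^j$.
\item Some $\Pi^j$ meets $Z(v^j,\ell^j)$. We write $J$ for the least such $j$, and $p$ for the point of $\Pi^J\cap Z(v^J,\ell^J)$ with the least $\xi=p\cdot v^J$.
\item The map $B^J(\xi)$ is invertible.
\end{enumerate}
The \emph{outcome} of a good block consists of the time $\ell^0+\dots+\ell^{J-1}+\xi$, the state $(q^J+\xi v^J,v_+)$ and the vector $w_+$. Here $v_+$ and $w_+$ are given by \eqref{scatter} with velocity $v^J$ and $b=-p_\perp$.
\end{definition}

For regular $z$ and any $w$, almost every $\bL$ gives a good block. Indeed, (1) follows from Siegel's formula and \eqref{unfold}, since boundaries and hyperplanes are null sets. Condition (3) follows in the same way from Lemma \ref{lem:linear}(a). For (2), Lemma \ref{lem:G} and the concavity of the logarithm give
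\begin{equation}\label{Gbound}
G(\ell)\le(1+\sigma D)^{-\ell/D}\qquad(0\le\ell\le D),
\end{equation}
so that $\prod_{j\geq1}G(\ell^j)=0$.

The Lorentz gas assigns the block $(z,0,\bL_\rho(z))$ to an initial state and the block $(z,w,\bL^*_\rho(z))$ to an exit state. The following lemma is proved in Section \ref{sec:stab}.

\begin{lemma}\label{lem:stab}
Let $z_\rho=(q_\rho,v_\rho)$ be initial states, or exit states, whose blocks converge to a good block $(z,w,\bL)$.

\textup{(a)} For small $\rho$ the particle starting from $z_\rho$ has a next collision. The elapsed time, the new exit state $(q_{\rho,+},v_{\rho,+})$ and the new exit vector converge to the outcome of the block.

\textup{(b)} Let $z'_\rho$ be states of the same kind, on the same scatterer as $z_\rho$ if they are exit states. Suppose that
\[
q'_\rho-q_\rho=o(h),\qquad (v'_\rho-v_\rho)/h\to\eta,\qquad\text{where }0<h=h_\rho=o(\rho).
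\]
Then the blocks of $z'_\rho$ converge to $(z,w,\bL)$. For small $\rho$ both particles next hit the same scatterer, and
\[
q'_{\rho,+}-q_{\rho,+}=o(h/\rho),\qquad\frac{v'_{\rho,+}-v_{\rho,+}}{h/\rho}\to K\eta .
\]
Here $K:v^\perp\to v_+^\perp$ is an isomorphism that depends only on the limit block, in a measurable way.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (P1) it is enough to treat $\mu=\lambda$. Let $\cD^\rho_m$ be the list of the times $T_1,\dots,T_m$ and of the blocks of $z_0,\dots,z_m$ in the Lorentz gas. Let $\beta^\rho_m$ be this list without the lattices of the last block.

We define a limit object. The state $z_0$ has law $\lambda$, and $\bL_0$ is independent of it with law $m_Y^\N$. The triple $(T_{l+1}-T_l,z_{l+1},w_{l+1})$ is the outcome of the block $(z_l,w_l,\bL_l)$, where $T_0=0$. For $l\geq1$, the sequence $\bL_l$ has law $m_E$ and is independent of everything before it. This is the flight process (F1)--(F3), together with some unused lattices. Let $\cD_m$ and $\beta_m$ be the corresponding lists.

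We prove by induction that the law of $z_m$ in the limit object is absolutely continuous, and that $\cD^\rho_m$ converges in law to $\cD_m$. The first assertion ensures that block $m$ is almost surely good, so that the next step is defined. The case $m=0$ is Proposition \ref{prop:empty}. Let $m\ge1$, and assume both assertions for all smaller indices.

\emph{Step 1: tightness.} By Lemma \ref{lem:stab}(a) and (P2), $\beta^\rho_m$ converges in law to $\beta_m$. In particular $T_m$ is tight. By Corollary \ref{cor:tight}, $\cD^\rho_m$ is tight. Pass to a subsequence along which it converges to a law $\nu$. The same corollary shows that under $\nu$,
\begin{equation}\label{ac}
\text{the law of }(z_m,\bL_m)\text{ is absolutely continuous with respect to }\lambda\times m_E .
\end{equation}
This proves the first assertion. Let $\nu_\beta$ be the conditional law of $\bL_m$ given $\beta_m=\beta$. It remains to show that $\nu_\beta=m_E$ almost surely.

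\emph{Step 2: invariance.} Fix a skew-symmetric matrix $R$, and compare $z_0=(q_0,v_0)$ with
\[
z_0'=(q_0,\exp(\rho^{m+1}R)v_0).
\]
The two initial states have the same law.

Take a sequence of initial states whose lists $\cD^\rho_m$ converge to a list $(\beta,\bL_m)$ in which the blocks $0,\dots,m-1$ are good and $z_m$ is regular. These conditions hold for $\nu$-almost every list. Apply Lemma \ref{lem:stab} successively with $h=\rho^{m+1},\rho^m,\dots,\rho^2$. We find that the lists $\beta^\rho_m$ of the perturbed states also converge to $\beta$. We also find that the $m$-th exit states satisfy
\[
q'_m-q_m=o(\rho),\qquad (v'_m-v_m)/\rho\to K_\beta Rv_0 ,
\]
where $K_\beta:v_0^\perp\to v_m^\perp$ is the product of the $m$ isomorphisms $K$. By Lemma \ref{lem:perturb}, the lattices of the last perturbed block converge to $u_{z_m}(K_\beta Rv_0)\bL_m$.

By (P2), $\nu$ is therefore invariant under
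\[
(\beta,\bL_m)\longmapsto\big(\beta,\ u_{z_m}(K_\beta Rv_0)\bL_m\big).
\]
As $R$ runs over a countable dense set, the vectors $K_\beta Rv_0$ are dense in $v_m^\perp$. Hence $\nu_\beta$ is almost surely invariant under the whole group $U_{z_m}$. This group depends on $\beta$ only through $z_m$.

\emph{Step 3: extremality.} Let $\bar\nu_z$ be the conditional law of $\bL_m$ given $z_m=z$. It is an average of the measures $\nu_\beta$ over lists $\beta$ with $z_m=z$. For almost every $z$ it is $U_z$-invariant by Step 2, and absolutely continuous with respect to $m_E$ by \eqref{ac}. By Lemmas \ref{lem:linear}(b) and \ref{lem:erg}, $m_E$ is ergodic for a flow contained in $U_z$. So $\bar\nu_z=m_E$, and extremality gives $\nu_\beta=m_E$ almost surely. This completes the induction and proves the first statement of the theorem.

\emph{Step 4: fixed times.} By \eqref{flux}, $\Prob(T_m<t)\le Ct/m$ for all small $\rho$. The same bound then holds in the limit, so $T_m\to\infty$ almost surely for $\Xi$. By \eqref{flux} and its analogue for the wall, the probability of a collision or a reflection in $(t-\delta,t+\delta)$ is at most $C\delta$ for all small $\rho$.

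Realize the convergence of the sequences $(z_0,T_1,z_1,\dots)$ almost surely. Both processes equal $\varphi_{t-T_m}z_m$ for $T_m\le t<T_{m+1}$, and the limit states $z_m$ are regular. A collision or reflection of $\Xi$ at time $t$ would thus force one of $\Xi_\rho$ in $(t-\delta,t+\delta)$ for all small $\rho$. So for fixed $t>0$ this event has probability zero. Outside it, $\Xi_\rho(t)\to\Xi(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:path}]
For the flight process, $\Prob(T_1=t)=0$ by Step 4. By (F1) and (F3), the probability that $T_1>t$ given $z_0$ is $\prod_jG(\ell^j(t))$. The bound follows from \eqref{Gbound}, because $\sum_j\ell^j(t)=t$.
\end{proof}

\section{Nondegenerate containers}\label{sec:containers}

Let $\Omega$ be convex, and let $\mathcal A$ be the set of oriented lines that meet $\Omega$. It is a connected manifold of dimension $2d-2$, and $\lambda$ projects to an absolutely continuous measure on it. Every line in $\mathcal A$ crosses the wall transversally. Hence
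\[
F_k=(v^0,v^k):\mathcal A\to S\times S
\]
is smooth, and it is real analytic if the wall is. If the Jacobian of every $F_k$ is nonzero almost everywhere, then $\Omega$ is nondegenerate by the inverse function theorem.

\begin{lemma}\label{lem:onto}
The image of $F_k$ contains every pair $(v,v')$ with $v\ne v'$.
\end{lemma}

\begin{proof}
We use the classical variational description of billiard trajectories. Choose $(x_1,\dots,x_k)\in\overline\Omega^{\,k}$ that maximizes
\[
v\cdot x_1+\sum_{i=1}^{k-1}|x_{i+1}-x_i|-v'\cdot x_k .
\]
As a function of the single variable $x_i$, this expression is convex and is not constant on $\Omega$. Let $g$ be a subgradient at the maximum point. Then $g\cdot(x-x_i)\le0$ for all $x\in\overline\Omega$. Also $g\ne0$, since otherwise the maximum would be a minimum as well. So $x_i\in\partial\Omega$, and $g$ is a positive multiple of the outer normal at $x_i$.

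In particular the subdifferential has empty interior, which implies that $x_i$ differs from its neighbors. Let $e_i$ be the direction of $x_{i+1}-x_i$ for $1\le i<k$, and put $e_0=v$ and $e_k=v'$. Then $g=e_{i-1}-e_i$. Two unit vectors that differ by a positive multiple of the outer normal are the incoming and outgoing directions of a transversal reflection. Thus the $x_i$ are consecutive reflection points of a trajectory with $v^0=v$ and $v^k=v'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:containers}]
By Lemma \ref{lem:onto} and Sard's theorem, the Jacobian of $F_k$ is not identically zero. If the wall is analytic, the Jacobian is therefore nonzero almost everywhere.

Support functions identify the smooth convex domains of positive curvature with an open subset of $C^\infty(S)$. The analytic domains are dense in it. Let $N_k(\Omega)$ be the set of lines in $\mathcal A$ at which the Jacobian of $F_k$ vanishes. Suppose that $\Omega_i\to\Omega$. A line that lies in infinitely many $N_k(\Omega_i)$ either lies in $N_k(\Omega)$ or is tangent to $\partial\Omega$, and the tangent lines form a null set. By Fatou's lemma, the measure of $N_k(\Omega)$ is an upper semicontinuous function of $\Omega$. So the domains for which all $N_k(\Omega)$ are null form a $G_\delta$ set. This set contains the analytic domains and is therefore dense.
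\end{proof}

\section{Exponential convergence to equilibrium}\label{sec:relax}

Let $\Omega$ be convex and nondegenerate. A \emph{renewal} of $\Xi$ is the beginning of a flight. Its \emph{state} is $(q,v)$, together with the exit vector if the flight starts with a collision. The future of the process depends only on this state, and consecutive renewals are at most $D$ apart. By Section \ref{sec:main}, the states that occur are almost surely regular. For a state on the wall, this refers to the trajectory that continues from it.

Put $\xi_0=1/(10\sigma)$. For a single flight, the next lemma is a weak form of estimates in \cite{MS3}.

\begin{lemma}\label{lem:lower}
Start $\Xi$ from a regular state. Let $s$ be the time and $b$ the impact vector of the first collision. Then the law of $(s,b)$ is at least $\frac12\,ds\,db$ on $\{0<s<\xi_0,\ |b|<1\}$.
\end{lemma}

\begin{proof}
Consider one flight. Let $Z=Z(v,\min(\ell,\xi_0))$, so that $\vol Z\le1/10$, and let $A\subset Z$ be a Borel set. If $\Pi$ has law $m_Y$, then by \eqref{unfold} and Siegel's formula the first point of $\Pi$ in $Z$ lies in $A$ with probability at least $\frac9{10}\vol A$.

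Now let $\Pi=\Lambda-w$. A primitive vector of $\Lambda$ in $A+w$ gives the first point, unless $Z+w$ contains a vector of $\Lambda$ linearly independent of it. For $d=2$ this cannot happen, because the determinant of the two vectors would be at most $4\xi_0<1$ in absolute value. For $d\ge3$, Rogers' formula \cite{Ro} states that the mean number of linearly independent pairs of vectors of $\Lambda$ in a product of two sets is the product of their volumes. In both cases the first point lies in $A$ with probability at least
\[
\Big(\frac1{\zeta(d)}-\frac1{10}\Big)\vol A\ge\frac12\vol A .
\]

This proves the bound on the first chord. By the first moment, the particle completes any number of chords of total length less than $\xi_0$ without a collision with probability at least $9/10$. So on the later chords the density is at least $(9/10)^2>1/2$.
\end{proof}

\begin{lemma}\label{lem:minor}
There are $n_0\in\N$, $\gamma>0$ and a probability measure $\pi$ on states with the following property. Start $\Xi$ from any regular state, and choose $n$ uniformly from $\{1,\dots,n_0\}$, independently of $\Xi$. Then the joint law of $T_n$ and the state after the $n$-th collision is at least $\gamma\,dt\times\pi$ for $t\in[2D+\xi_0,\,4D+\xi_0]$.
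\end{lemma}

\begin{proof}
Let $(x_1,e_0)\in\overline\Omega\times S$ and $n\ge4$. We call $(x_2,\dots,x_n)\in\Omega^{n-1}$ a \emph{path} if, for $1\le i<n$, the side $x_{i+1}-x_i$ has length in $(0,\xi_0)$ and its direction $e_i$ differs from $e_{i-1}$. By convexity, a path does not touch the wall except possibly at $x_1$.

By \eqref{scatter}, $b\mapsto v_+$ is a diffeomorphism of the open unit ball of $v^\perp$ onto $S\setminus\{v\}$. Apply Lemma \ref{lem:lower} at each of the first $n$ collisions; after the first one, only the bound for a single flight is needed. Consider the first collision time $s$, the later collision points $x_2,\dots,x_n$ and the last impact vector $b$. Their joint law is at least
\[
\psi_n(x_1,e_0;x_2,\dots,x_n)\,ds\,dx_2\cdots dx_n\,db
\]
on the set where $s<\xi_0$ and $(x_2,\dots,x_n)$ is a path. Here $(x_1,e_0)$ is the state of the empty billiard at time $s$, and $\psi_n$ is positive and jointly continuous on paths.

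The map that sends a path to its length, its endpoint $x_n$ and its last direction $e_{n-1}$ is a submersion. Indeed, $x_{n-1}$ and $x_n$ control the last two quantities, and the gradient of the length in $x_2$ is $e_1-e_2\ne0$.

Fix $(x_*,e_*)\in M$. For each point $(x_1,e_0,\tau)$ of the compact set $\overline\Omega\times S\times[2D,4D+\xi_0]$ there is a path of length $\tau$ that ends at $x_*$ with direction $e_*$. To build it, follow a nearly straight polygon from $x_1$ to a point close to $x_*$, and use up the remaining length in a zigzag. By the submersion property, the image of $\psi_n\,dx_2\cdots dx_n$ has density bounded below near $(\tau,x_*,e_*)$, uniformly for all starting data near $(x_1,e_0)$.

By compactness, finitely many of these neighborhoods suffice. We obtain $n_0$, a constant $c>0$ and a neighborhood $W$ of $(x_*,e_*)$ such that, for all $(x_1,e_0)$, the sum over $n\le n_0$ of the image measures has density at least $c$ on $[2D,4D+\xi_0]\times W$. Now $T_n=s+\tau$, and we integrate over $s\in(0,\xi_0)$. The state after the $n$-th collision is a function of $(x_n,e_{n-1},b)$. We take for $\pi$ the image under this function of the normalized Lebesgue measure on $\{(x_n,e_{n-1})\in W,\ |b|<1\}$.
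\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
Let $T=5D+\xi_0$. Consider the first renewal at or after time $kT$. Let $\Theta_k$ consist of its state and its delay after $kT$, which lies in $[0,D]$. Then $(\Theta_k)$ is a homogeneous Markov chain.

For every delay $a\in[0,D]$, the interval $a+[2D+\xi_0,4D+\xi_0]$ contains $I=[3D+\xi_0,4D+\xi_0]$. By Lemma \ref{lem:minor} and the Markov property at renewals, the law of $\Theta_{k+1}$ given $\Theta_k$ is almost surely at least $\gamma D\,\pi'$. Here $\pi'$ is the law of $\Theta_1$ for a process that is started with a state of law $\pi$ at a uniform time in $I$.

Consequently, for two initial laws, the total variation distance between the laws of $\Theta_k$ is at most $(1-\gamma D)^k$. For $t\ge kT+D$ the law of $\Xi(t)$ is obtained from that of $\Theta_k$ by a fixed Markov kernel, so the same bound holds for $\Xi(t)$. Finally, the Lorentz gas preserves the Liouville measure outside the scatterers, whose total volume tends to zero. By Theorem \ref{thm:main}, $\Xi(t)$ therefore has law $\lambda$ for all $t$ when $\mu=\lambda$. Comparing a general $\mu$ with $\lambda$ proves the theorem.
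\end{proof}

\section{Stability of a collision}\label{sec:stab}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
Write $q^j_\rho,v^j_\rho,\ell^j_\rho$ for the chords of the empty trajectory of $z_\rho$. They converge to the chords of $z$. By hypothesis and \eqref{exitlattice}, $\Lambda^j_\rho(z_\rho)\to\Pi^j$ for every $j$.

(a) The $j$-th chord can meet the closed ball of radius $\rho$ about $y\in\varepsilon\cL$ only if the corresponding point $x\in\Lambda^j_\rho(z_\rho)$ satisfies
\[
|x_\perp|\le1,\qquad-\rho\le x\cdot v^j_\rho\le\ell^j_\rho+\rho .
\]
By conditions (1) and (2) for a good block, for small $\rho$ and $j\le J$ there are only two kinds of such points.

The first kind is the point of $\Lambda^0_\rho(z_\rho)$ that stands for the scatterer the particle is leaving, if there is one. This scatterer is convex, so the first chord does not meet it again.

The second kind consists of the points of $\Lambda^J_\rho(z_\rho)$ that converge to points of $\Pi^J\cap Z(v^J,\ell^J)$. Their centers converge to interior points of the $J$-th chord of $z$, and so they belong to $\cP_\rho$. These points satisfy $|x_\perp|<1$, and their coordinates along the chord have distinct limits.

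Hence the particle follows the empty billiard through $J$ reflections. It then hits the scatterer $y_\rho$ whose point converges to $p$. Write
\begin{equation}\label{center}
y_\rho=q^J_\rho+\xi_\rho v^J_\rho-\rho b_\rho,\qquad b_\rho\perp v^J_\rho .
\end{equation}
Then $b_\rho$ is the impact vector, $b_\rho\to-p_\perp$ and $\xi_\rho\to\xi$. Part (a) follows from the continuity of \eqref{scatter}.

(b) Since $h=o(\rho)$, Lemma \ref{lem:perturb} applies with the limit vector $0$. So the lattices of $z'_\rho$ are obtained from those of $z_\rho$ by maps that tend to the identity and match equal centers. For exit states, the unit normals at the two exit points differ by $|q'_\rho-q_\rho|/\rho=o(1)$, so the exit vectors have the same limit. Thus the blocks of $z'_\rho$ converge to $(z,w,\bL)$. By the proof of (a), the second particle also hits $y_\rho$ after $J$ reflections.

Let $\delta q$ and $\delta v$ be the differences of the initial points and of the directions of the two $J$-th chords. By smoothness,
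\[
\delta v=h\eta^J+o(h),\qquad\delta q=O(h),\qquad(\delta q)_\perp=h\zeta^J+o(h).
\]
Let $P'$ be the orthogonal projection onto $(v^J_\rho+\delta v)^\perp$. Then $P'v^J_\rho=-\delta v+O(h^2)$ and $P'b_\rho=b_\rho+O(h)$. By \eqref{center}, the impact vector $b'_\rho$ of the second particle satisfies
\[
\rho b'_\rho=P'(q^J_\rho+\delta q-y_\rho)=\rho b_\rho+h(\zeta^J+\xi\eta^J)+o(h).
\]
That is,
\[
b'_\rho-b_\rho=(h/\rho)\big(B^J(\xi)\eta+o(1)\big).
\]
The incoming directions differ by $O(h)=o(h/\rho)$. The vectors $n$ and $v_+$ in \eqref{scatter} are smooth functions of $(v,b)$ for $|b|<1$. So the exit points $y_\rho+\rho n$ differ by $O(h)=o(h/\rho)$, and
\[
v'_{\rho,+}-v_{\rho,+}=(h/\rho)\big(K\eta+o(1)\big),\qquad K=\frac{\partial v_+}{\partial b}\,B^J(\xi),
\]
where the derivative is taken at $(v^J,-p_\perp)$. The map $b\mapsto v_+$ is a diffeomorphism onto $S\setminus\{v^J\}$, and $B^J(\xi)$ is invertible by condition (3). Hence $K$ is an isomorphism.
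\end{proof}

\begin{thebibliography}{99}
\bibitem{At} J. S. Athreya, \emph{Random affine lattices}, Contemp. Math. 639 (2015), 169--174.
\bibitem{BBS} C. Boldrighini, L. A. Bunimovich and Ya. G. Sinai, \emph{On the Boltzmann equation for the Lorentz gas}, J. Stat. Phys. 32 (1983), 477--501.
\bibitem{BGW} J. Bourgain, F. Golse and B. Wennberg, \emph{On the distribution of free path lengths for the periodic Lorentz gas}, Comm. Math. Phys. 190 (1998), 491--508.
\bibitem{CG} E. Caglioti and F. Golse, \emph{On the Boltzmann--Grad limit for the two dimensional periodic Lorentz gas}, J. Stat. Phys. 141 (2010), 264--317.
\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.
\bibitem{Ga} G. Gallavotti, \emph{Divergences and the approach to equilibrium in the Lorentz and the wind-tree models}, Phys. Rev. 185 (1969), 308--322.
\bibitem{Go} F. Golse, \emph{On the periodic Lorentz gas and the Lorentz kinetic equation}, Ann. Fac. Sci. Toulouse Math. 17 (2008), 735--749.
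\bibitem{Iv} V. Ya. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980), 98--106.
\bibitem{LM} C. Lutsko and J. Marklof, \emph{Loss of memory in the periodic Ehrenfest model with small polyhedral scatterers}, arXiv:2609.04371.
\bibitem{MS1} J. Marklof and A. Str\"ombergsson, \emph{The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems}, Ann. of Math. 172 (2010), 1949--2033.
\bibitem{MS2} J. Marklof and A. Str\"ombergsson, \emph{The Boltzmann--Grad limit of the periodic Lorentz gas}, Ann. of Math. 174 (2011), 225--298.
\bibitem{MS3} J. Marklof and A. Str\"ombergsson, \emph{The periodic Lorentz gas in the Boltzmann--Grad limit: asymptotic estimates}, Geom. Funct. Anal. 21 (2011), 560--647.
\bibitem{MS4} J. Marklof and A. Str\"ombergsson, \emph{Power-law distributions for the free path length in Lorentz gases}, J. Stat. Phys. 155 (2014), 1072--1086.
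\bibitem{MS5} J. Marklof and A. Str\"ombergsson, \emph{Generalized linear Boltzmann equations for particle transport in polycrystals}, Appl. Math. Res. Express (2015), 274--295.
\bibitem{MS6} J. Marklof and A. Str\"ombergsson, \emph{Kinetic theory for the low-density Lorentz gas}, Mem. Amer. Math. Soc. 294 (2024); arXiv:1910.04982.
\bibitem{Mo} C. C. Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. 86 (1980), 155--169.
\bibitem{Pi} F. Pieroni, \emph{Convergence to the equilibrium for the kinetic transport equation in the two-dimensional periodic Lorentz gas}, arXiv:2504.06839.
\bibitem{Ra1} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.
\bibitem{Ra2} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.
\bibitem{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.
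\bibitem{Sh} N. A. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. 177 (2009), 509--532.
\bibitem{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.
\bibitem{Sp} H. Spohn, \emph{The Lorentz process converges to a random flight process}, Comm. Math. Phys. 60 (1978), 277--290.
\bibitem{Ta} S. Tabachnikov, \emph{Billiards}, Panor. Synth. 1, Soc. Math. France, 1995.
\bibitem{Zh} H. Zhang, \emph{Locally unipotent invariant measures and limit distribution of a sequence of polynomial trajectories on homogeneous spaces}, arXiv preprint, 2020.
\end{thebibliography}

\end{document}
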